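\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ocal}{\mathcal{O}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{thA}{Theorem 1}
\newtheorem*{thB}{Theorem 1'}
\newtheorem*{thC}{Theorem 2}
\newtheorem*{frA}{Théorème 1}
\newtheorem*{frB}{Théorème 1'}
\newtheorem*{frC}{Théorème 2}

\title{A minimal subshift whose spectrum has no gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a uniformly recurrent word over a finite set of real numbers whose factors have dense transfer matrices in $\SL$, at every energy of an open interval. The spectrum of its Schrödinger operator is exactly the closure of this interval, which can have any length greater than $4$. Thus the spectrum of a minimal aperiodic subshift need not be a Cantor set.
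\end{abstract}

\selectlanguage{french}
\begin{abstract}
Nous construisons un mot uniformément récurrent, sur un ensemble fini de réels, dont les facteurs ont des matrices de transfert denses dans $\SL$ pour toute énergie d'un intervalle ouvert. Le spectre de son opérateur de Schrödinger est exactement l'adhérence de cet intervalle, qui peut avoir n'importe quelle longueur strictement supérieure à $4$. Le spectre d'un sous-décalage minimal apériodique n'est donc pas toujours un ensemble de Cantor.
\end{abstract}

\section{Introduction}

Un mot bi-infini $x$, dont les lettres sont prises dans un ensemble fini de réels, peut servir de potentiel à l'opérateur de Schrödinger
\[
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+x_n\psi(n),\qquad \psi\in\ell^2(\Z).
\]
Quand $x$ parcourt un sous-décalage \emph{minimal}, dans lequel chaque facteur revient à intervalles bornés, le spectre de $H_x$ ne dépend pas de $x$. On l'appelle \emph{spectre} du sous-décalage. Par exemple, un mot périodique donne une réunion finie d'intervalles, alors qu'un mot sturmien donne un ensemble de Cantor de mesure nulle \cite{BIST}.

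Ce second comportement est très répandu. Damanik et Lenz l'ont établi sous la condition de Boshernitzan \cite{DLa}, que vérifient presque tous les mots d'Arnoux-Rauzy \cite{DLb}. Simon a conjecturé, pour les analogues unitaires de ces opérateurs, que le spectre de tout sous-décalage minimal apériodique est de mesure nulle \cite[Conjecture 12.8.2]{Sim}. Avila, Damanik et Zhenghe Zhang ont réfuté cette conjecture dans les deux cadres \cite{ADZ}. Zhiyuan Zhang a ensuite obtenu un spectre de mesure positive avec une complexité $O(n^{1+\varepsilon})$, pour une famille dénombrable de potentiels fixée à l'avance \cite{Zha}.

Ces résultats portent sur la mesure du spectre. La construction de \cite{ADZ} abandonne à chaque étape un petit ensemble d'énergies, et ne dit rien de son intérieur. À notre connaissance, la question topologique restait ouverte. Le spectre d'un sous-décalage minimal apériodique est-il toujours un ensemble de Cantor ?

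La réponse est négative, et le spectre peut même être connexe.

\begin{frA}
Un intervalle compact est le spectre d'un sous-décalage minimal apériodique sur un alphabet fini de réels si et seulement si sa longueur est strictement supérieure à $4$.
\end{frA}

La même construction s'applique dans le cadre d'origine de la conjecture de Simon.

\begin{frB}
Il existe un sous-décalage minimal apériodique de coefficients de Verblunsky, sur un alphabet fini, dont les mesures ont pour support le cercle unité tout entier.
\end{frB}

Le plan de la preuve est emprunté à Andrieu \cite{And}, les matrices de transfert prenant la place des différences de facteurs abélianisés. Il permet aussi de traiter tous les potentiels à la fois, avec une complexité presque linéaire.

\begin{frC}
Soit $g$ une fonction tendant vers $+\infty$. Il existe un sous-décalage binaire minimal apériodique, ayant au plus $n\,g(n)$ facteurs de longueur $n$ pour $n$ assez grand, sur lequel tout potentiel localement constant a un spectre d'intérieur non vide.
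\end{frC}

\selectlanguage{english}
\section{Introduction (short English version)}

Sturmian Schrödinger operators have a Cantor spectrum of zero measure \cite{BIST}. So do those of all aperiodic subshifts satisfying Boshernitzan's condition \cite{DLa}, including almost all Arnoux-Rauzy subshifts \cite{DLb}. Simon conjectured, in the unitary setting, that zero measure holds for every minimal aperiodic subshift \cite[Conjecture 12.8.2]{Sim}. Avila, Damanik and Zhenghe Zhang gave counterexamples in both settings \cite{ADZ}. Zhiyuan Zhang then obtained positive measure with complexity $O(n^{1+\varepsilon})$, for a prescribed countable family of potentials \cite{Zha}.

These results do not decide whether the spectrum of a minimal aperiodic subshift must be a Cantor set. (An example in \cite{ADZ} has an interval in its spectrum, but its potential is quasi-periodic and takes infinitely many values.) As far as we know, this question was open. We show that the spectrum may have no gap at all.

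\begin{thA}
A compact interval is the spectrum of a minimal aperiodic subshift over a finite real alphabet if and only if its length is greater than $4$.
\end{thA}

The ``only if'' part is known \cite{KS,DHKS}. In the original setting of Simon's conjecture, we obtain the largest possible spectrum.

\begin{thB}
There exists a minimal aperiodic subshift of Verblunsky coefficients, over a finite alphabet, whose measures have the whole unit circle as support.
\end{thB}

The next theorem strengthens Zhiyuan Zhang's in its conclusion, its complexity bound and its range of potentials.

\begin{thC}
Let $g:\N\to\R$ tend to $+\infty$. There exists a minimal aperiodic subshift $X\subset\{0,1\}^\Z$, with at most $n\,g(n)$ factors of length $n$ for all large $n$, such that the spectrum of every locally constant potential $f:X\to\R$ contains an interval.
\end{thC}

The plan comes from Andrieu's construction of an Arnoux-Rauzy word for which every vector of $\Z^3$ is a difference of abelianized factors \cite{And}. She shows that each target is accessible. She then observes that a prefix already chosen costs nothing, because the target can be pulled back by the inverse of its matrix. Finally she visits the targets one after the other. We follow these three steps with open subsets of $\SL$ as targets. The additional difficulty is to do so for all energies at once, up to the edges of the spectrum.

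Three other ideas are borrowed. Words made of a common prefix followed by powers of an elliptic word appear in \cite{ADZ}. Covering arguments that keep matrix products bounded appear in work of Bochi, Bonatti and Díaz \cite{BBD}. The reflection of a ground state, which we use to fix the edges, is familiar from the random displacement model \cite{BLS}.

\section{Preliminaries}

For a set $S$ of finite words, $S^+$ is the set of nonempty concatenations of words of $S$. A \emph{real word} is a word whose letters are real numbers. Its mirror image is written $\tilde w$, and $-w$ is obtained by changing the sign of every letter. An infinite word over a finite alphabet is \emph{uniformly recurrent} if each of its factors occurs with bounded gaps. The bi-infinite words with the same factors then form a minimal subshift, which has no periodic point unless the word is periodic.

\medskip
The \emph{transfer matrix} of a real word $w=w_1\cdots w_n$ at the energy $E\in\R$ is
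\[
A_E(w)=M(E-w_n)\cdots M(E-w_1),\qquad M(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\]
It maps $(\psi(1),\psi(0))$ to $(\psi(n+1),\psi(n))$ for every solution of
\begin{equation}\label{eq:eigen}
\psi(i+1)+\psi(i-1)+w_i\psi(i)=E\psi(i),\qquad 1\le i\le n.
\end{equation}
With $D=\mathrm{diag}(1,-1)$, one checks letter by letter that
\begin{equation}\label{eq:sym}
A_E(\tilde w)=DA_E(w)^{t}D,\qquad A_{-E}(-w)=(-1)^{n}DA_E(w)D.
\end{equation}
We use three classical facts.
\begin{itemize}
\item[(A)] If $E$ is outside the spectrum of a minimal subshift over a finite real alphabet, there are $C>0$ and $\tau>1$ such that $\|A_E(w)\|\ge C\tau^{|w|}$ for all its factors $w$ (Johnson \cite{Joh}; see also \cite{ADZ}).
\item[(B)] The trace of $A_E(w)$ is a polynomial of degree $|w|$ in $E$. The set where it lies in $[-2,2]$ is the spectrum of the periodic word $\cdots ww\cdots$, and is a finite union of nondegenerate intervals.
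\item[(C)] If $uv\ne vu$, then $A_E(u)$ and $A_E(v)$ commute for only finitely many $E$. Indeed, the ratio of the entries of the first column of $A_E(w)$ is the continued fraction $E-w_n-1/(E-w_{n-1}-\cdots)$, which determines $w$ as a function of $E$.
\end{itemize}

A matrix $A\in\SL$ is \emph{elliptic} if $|\tr A|<2$. It is then conjugate to a rotation, its centralizer is a circle, and $A^{-1}$ is a limit of positive powers of $A$. Set
\[
J(A,B)=|(\tr A)^2-4|+|\tr(ABA^{-1}B^{-1})-2|.
\]
Jørgensen's inequality \cite{Jor} states that $J(A,B)\ge1$ whenever $A$ and $B$ generate a discrete nonelementary group. Here \emph{nonelementary} means that the group fixes no point of the hyperbolic plane and preserves no set of one or two boundary points.

\begin{definition}
A pair $(A,B)$ of matrices of $\SL$ is a \emph{steering pair} if $A$ is elliptic and, for some $n\ge1$, we have $A^nB\ne BA^n$ and $J(A^n,B)<1$. We denote by $\Ocal$ the set of steering pairs.
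\end{definition}

The set $\Ocal$ is open. It contains every noncommuting pair $(A,B)$ in which $A$ is elliptic of infinite order, since the powers of $A$ then accumulate at the identity and have the same centralizer as $A$. We fix a countable base $O_0,O_1,O_2,\dots$ of nonempty open subsets of $\SL$, with $O_0\times O_1\subset\Ocal$.

Some statements will be applied with a parameter other than the energy. Consider any matrices $A_\theta(w)\in\SL$ that depend continuously on a point $\theta$ of a metric space and satisfy $A_\theta(uv)=A_\theta(v)A_\theta(u)$. A set $S$ of words \emph{steers} $\theta$ if $(A_\theta(a),A_\theta(a'))\in\Ocal$ for some $a,a'\in S$. This is an open condition on $\theta$. A \emph{pattern} over $S$ is a tuple $\pi=(a,a';j_1,\dots,j_t)$ with $a,a'\in S$, $t\ge1$ and $j_i\ge0$. For an integer $N\ge0$, it defines the word
\[
\pi(N)=a^{N+j_1}a'\,a^{N+j_2}a'\cdots a^{N+j_t}a'.
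\]

Finally, we fix a real number $b>2$.

\begin{definition}
A nonempty real word $w$ of length $n$ is \emph{neutral} if, for each of the words $w$ and $-w$, the solution of \eqref{eq:eigen} with $E=b$ and $\psi(0)=\psi(1)=1$ is positive on $\{0,\dots,n+1\}$ and satisfies $\psi(n)=\psi(n+1)=1$.
\end{definition}

A concatenation of neutral words is neutral.

\section{Results}\label{sect:results}

\begin{lemma}\label{lem:access}
For any $E\in(-b,b)$ and any nonempty open set $O\subset\SL$, there is a neutral word $w$ with $A_E(w)\in O$.
\end{lemma}

We postpone the proof to Section \ref{sect:proof}. The next lemma shows that two well-chosen words already give access to every target.

\begin{lemma}\label{lem:dense}
Let $(A,B)\in\Ocal$ and let $R\in\SL$ commute with $A$. Then the matrices $BRA^j$, $j\ge0$, generate a dense subsemigroup of $\SL$.
\end{lemma}

\begin{proof}
Write $R_s$ for the rotation matrix of angle $s$. After a conjugation, $A$ and $R$ are rotations. Let $A^n=R_t$ be the power given by the definition of $\Ocal$. Write $B=R_\alpha\,\mathrm{diag}(\lambda,\lambda^{-1})R_\beta$ with $\lambda\geq1$, and set $y=\lambda+\lambda^{-1}$. Since $R_t$ and $B$ do not commute, $y>2$ and $\sin t\ne0$. A direct computation gives, for all $s$,
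\[
\tr(BR_s)=y\cos(\alpha+\beta+s),\qquad J(R_t,BR_s)=y^2\sin^2t.
\]
In particular $0<|\sin t|<1/y$. Let $d$ be the distance from $t$ to $\pi\Z$. Modulo $\pi$, the nonnegative multiples of $t$ come within $d$ of every angle. Hence some generator $C=BRA^j$ satisfies $|\tr C|\le y\sin d<1$, and is elliptic.

Let $\Gamma$ be the closure of the semigroup. It contains $C^{-1}$, hence $A=C^{-1}\cdot BRA^{j+1}$, hence $A^{-1}$. It therefore contains the inverses of all the generators, and is a closed subgroup.

On the hyperbolic plane, $R_t$ is a rotation of angle $\pm2t\notin\pi\Z$. It fixes only its center and preserves no set of one or two boundary points. The matrix $C$ moves this center. So $R_t$ and $C$ generate a nonelementary group, and $J(R_t,C)<1$ shows that $\Gamma$ is not discrete.

The Lie algebra of $\Gamma$ is thus nonzero, and invariant under conjugation by $R_t$ and $C$. The only proper nonzero subspaces of $\mathfrak{sl}_2(\R)$ invariant under $R_t$ are the line of antisymmetric matrices and the plane of symmetric ones. The line is not invariant under $C$, and the plane is not a subalgebra. Hence $\Gamma=\SL$.
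\end{proof}

A target can also be reached after an arbitrary prefix, with finitely many words for a whole compact set of parameters.

\begin{lemma}\label{lem:prefix}
Let $S$ be a finite set of words that steers every point of a compact set $P$. For any $p\in S^+$ and any nonempty open set $O\subset\SL$, there is a finite set $\Lambda$ of patterns over $S$ such that, for every $\theta\in P$ and every $N\ge0$, some $\pi\in\Lambda$ satisfies $A_\theta(p\cdot\pi(N))\in O$.
\end{lemma}

\begin{proof}
After covering $P$ by finitely many compact sets, we may assume that the same words $a,a'$ steer every $\theta\in P$. Put $A=A_\theta(a)$ and $B=A_\theta(a')$. Since $A$ is elliptic and continuous in $\theta$, the set of pairs $(\theta,R)$, with $\theta\in P$ and $R\in\SL$ commuting with $A$, is compact.

For each such pair, apply Lemma \ref{lem:dense} to the pulled-back target $O\,A_\theta(p)^{-1}$. We get integers $j_1,\dots,j_t$ with
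\[
(BRA^{j_t})\cdots(BRA^{j_1})\,A_\theta(p)\in O.
\]
This condition is open in $(\theta,R)$, so finitely many sequences $(j_1,\dots,j_t)$ suffice. For $R=A^N$, the product is $A_\theta(p\cdot\pi(N))$.
\end{proof}

The interval $(-b,b)$ is not compact. Near its ends, we rely on neutrality instead.

\begin{lemma}\label{lem:edges}
\begin{itemize}
\item[(i)] If every factor of a bi-infinite word $x$ over a finite real alphabet is a factor of a neutral word, then the spectrum of $H_x$ is contained in $[-b,b]$.
\item[(ii)] If $u,v$ are neutral and $uv\ne vu$, there is $\delta>0$ such that $\{u,v\}$ steers every $E$ with $b-\delta<|E|<b$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\psi$ be finitely supported. To compute $\langle\psi,H_x\psi\rangle$, we may replace $x$ by a periodic repetition of a neutral word. The equation $H_x\varphi=b\varphi$ then has a positive solution, and
\[
\langle\psi,(b-H_x)\psi\rangle=\sum_n\varphi(n)\varphi(n+1)\left|\frac{\psi(n+1)}{\varphi(n+1)}-\frac{\psi(n)}{\varphi(n)}\right|^2\ge0.
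\]
So $H_x\le b$. Likewise $H_{-x}\le b$, and $H_{-x}$ is unitarily equivalent to $-H_x$.

(ii) The matrices $A_b(u)$ and $A_b(v)$ both fix the vector $(1,1)$. They are therefore unipotent and commute, so $J(A_E(u),A_E(v))\to0$ as $E\to b$. Since $\tr A_b(u)=2$, the point $b$ belongs to the spectrum of $\cdots uu\cdots$, and by (i) it is its maximum. By (B), $A_E(u)$ is elliptic for $E<b$ close to $b$. By (C), it does not commute with $A_E(v)$ for such $E$. This settles the right end. For the left end, apply the same argument to $-u$ and $-v$ and use \eqref{eq:sym}.
\end{proof}

We can now build a single word that reaches all targets at all energies.

\begin{proposition}\label{prop:word}
There is a uniformly recurrent word $w_\infty$ over a finite real alphabet, with infinitely many neutral prefixes, such that for every $E\in(-b,b)$ the matrices $A_E(u)$ of its factors $u$ are dense in $\SL$.
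\end{proposition}

\begin{proof}
We define by induction finite sets $S_k$ of neutral words, each of which steers all of $(-b,b)$.

By Lemma \ref{lem:access}, applied to $O_0$ and $O_1$, every $E\in(-b,b)$ is steered by two neutral words. Two such words do not commute. By Lemma \ref{lem:edges}(ii), any one of these pairs also steers all the energies of $(-b,b)$ that are close enough to $\pm b$. The remaining energies form a compact set, so finitely many pairs suffice. Their union is $S_0$, and the letters occurring in $S_0$ form the alphabet.

Given $S_k$, let $p_k$ be the concatenation of all its words, in any order. Choose $u,v\in S_k$ with $uv\ne vu$. The words $p_kuv$ and $p_kvu$ are distinct and have the same length, so they do not commute. By Lemma \ref{lem:edges}(ii), they steer the energies with $b-\delta_k<|E|<b$, for some $\delta_k\in(0,2^{-k})$. Apply Lemma \ref{lem:prefix} to $S_k$, the prefix $p_k$, the compact interval $I_k=[-b+\delta_k,b-\delta_k]$, and each of the targets $O_0,\dots,O_{k+1}$. Let $\Lambda_k$ be the union of the resulting sets of patterns, and put
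\[
S_{k+1}=\{p_kuv,\ p_kvu\}\cup\{p_k\cdot\pi(0):\pi\in\Lambda_k\}.
\]
These words are neutral. They steer $I_k$, because $O_0\times O_1\subset\Ocal$, and so they steer $(-b,b)$.

Each $p_k$ is a proper prefix of $p_{k+1}$. Let $w_\infty$ be the limit of these neutral words. For every $k$, it is a concatenation of words of the finite set $S_{k+1}$, all of which begin with $p_k$. So $p_k$ occurs with bounded gaps, and $w_\infty$ is uniformly recurrent. Every word of every $S_k$ is a factor of $w_\infty$. Finally, each $E\in(-b,b)$ lies in $I_k$ for all large $k$, so the matrices of the factors meet every $O_i$.
\end{proof}

\begin{corollary}\label{cor:aperiodic}
The word $w_\infty$ is not periodic.
\end{corollary}

\begin{proof}
The factors of a periodic word $uuu\cdots$ have the form $su^ns'$, with $n\geq 0$ and finitely many choices of $s,s'$. Their matrices lie in finitely many sets $gZg'$, where $Z$ is the closure of the group generated by $A_E(u)$. The closed subgroup $Z$ is abelian, so these sets are nowhere dense.
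\end{proof}

It remains to pass from matrices to the spectrum.

\begin{proposition}\label{prop:spectrum}
Let $w$ be a uniformly recurrent word over a finite real alphabet. If the matrices $A_E(u)$ of its factors are dense in $\SL$, then $E$ is in the spectrum of its subshift.
\end{proposition}

\begin{proof}
Infinitely many factors satisfy $\|A_E(u)\|\le2$. Their lengths are unbounded, and (A) applies.
\end{proof}

\begin{thA}
A compact interval is the spectrum of a minimal aperiodic subshift over a finite real alphabet if and only if its length is greater than $4$.
\end{thA}

\begin{proof}
Adding a constant to all letters translates the spectrum, so we may assume that the interval is centered at $0$.

A Schrödinger operator on $\ell^2(\Z)$ whose spectrum is contained in $[-2,2]$ has zero potential \cite{KS,DHKS}. This excludes the lengths at most $4$.

For $b>2$, take the subshift of $w_\infty$. It is minimal, and aperiodic by Corollary \ref{cor:aperiodic}. Its spectrum is closed, contains $(-b,b)$ by Propositions \ref{prop:word} and \ref{prop:spectrum}, and is contained in $[-b,b]$ by Lemma \ref{lem:edges}(i).
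\end{proof}

\begin{proof}[Proof of Theorem 1']
The letters are now complex numbers $\alpha$ with $|\alpha|<1$, and the parameter is a point $\zeta$ of the unit circle. The normalized Szegő matrix at $z=\zeta^2$ is
\[
A_\zeta(\alpha)=Q(\alpha)\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad Q(\alpha)=\frac1{\sqrt{1-|\alpha|^2}}\begin{pmatrix}1&-\bar\alpha\\-\alpha&1\end{pmatrix}.
\]
It belongs to $\mathrm{SU}(1,1)$, which we identify with $\SL$ by a fixed conjugation. The analogue of (A) holds: if $\zeta^2$ is outside the common essential support of the measures of a minimal subshift, then the matrices of the factors grow exponentially, uniformly in the factor (see \cite[Theorem 12.8.1]{Sim} and \cite{DFLY}).

Fix $\zeta$. The closure of the semigroup generated by all the $A_\zeta(\alpha)$ contains $A_\zeta(0)^{-1}$, hence every $Q(\alpha)$. These are the positive matrices of $\mathrm{SU}(1,1)$. They are stable under inversion and generate the group, so the semigroup is dense. Thus every $\zeta$ is steered by two words, and by compactness a finite set $S_0$ steers the whole circle.

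Now repeat the induction of Proposition \ref{prop:word}, with the circle in place of $I_k$ and without the words $p_kuv$, $p_kvu$. The proofs of Corollary \ref{cor:aperiodic} and Proposition \ref{prop:spectrum} apply unchanged.
\end{proof}

\section{Proof of Lemma \ref{lem:access}}\label{sect:proof}

We follow the ratios of consecutive values of the two solutions that define neutrality. A letter $x$ acts on pairs of positive numbers by
\[
\tau_x(r,s)=\Big(b-x-\frac1r,\ b+x-\frac1s\Big).
\]
Reading a real word from left to right, starting from $(1,1)$, gives a path, as long as both coordinates remain positive. The word is a \emph{loop} if they do remain positive and the path ends at $(1,1)$. We first show that loops reach every target. The following lemma explains why this is useful.

\begin{lemma}\label{lem:mirror}
If $w$ is a loop, then $w\tilde w$ is neutral.
\end{lemma}

\begin{proof}
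Let $n=|w|$, and let $\psi$ solve \eqref{eq:eigen} for $w$, with $E=b$ and $\psi(0)=\psi(1)=1$. The ratios $\psi(i+1)/\psi(i)$ are the first coordinates along the path. So $\psi$ is positive and $\psi(n+1)=\psi(n)$. Setting $\psi(2n+1-i)=\psi(i)$ extends it to a positive solution for $w\tilde w$, with $\psi(2n)=\psi(2n+1)=1$. The second coordinate gives the same conclusion for $-w$.
\end{proof}

Let $K=[2-b,b-2]$. For $x\in K$, the map $\tau_x$ preserves $[1,\infty)^2$. Hence the path of any word over $K$ stays in this quadrant, and the next lemma closes it with two letters.

\begin{lemma}\label{lem:close}
There are continuous real functions $x,y$ on $[1,\infty)^2$ such that $\tau_x(r,s)$ has positive coordinates and $\tau_y\circ\tau_x(r,s)=(1,1)$.
\end{lemma}

\begin{proof}
Put $m=2b-2>2$ and $t=2b-1/r-1/s\ge m$. The polynomial $Y^2-tY+t/m$ has discriminant $t(t-4/m)>0$. Its roots $r'<s'$ are positive, depend continuously on $(r,s)$, and satisfy
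\[
r'+s'=t,\qquad \frac1{r'}+\frac1{s'}=m.
\]
Take $x=b-1/r-r'$ and $y=b-1-1/r'$. Then $\tau_x(r,s)=(r',s')$ and $\tau_y(r',s')=(1,1)$.
\end{proof}

\begin{proposition}\label{prop:loops}
For every $E\in(-b,b)$, the matrices $A_E(w)$ of the loops $w$ are dense in $\SL$.
\end{proposition}

\begin{proof}
Since $|E|<b$, the intervals $(E-2,E+2)$ and $(2-b,b-2)$ meet. Choose $c$ in their intersection such that the elliptic matrix $M(E-c)$ has infinite order. It does not commute with $M(E-c')$ for $c'\in K\setminus\{c\}$. By Lemma \ref{lem:dense}, the matrices $A_E(u)$ of the words $u$ over $K$ are dense.

Fix such a word $u$. By Lemma \ref{lem:close}, there are letters $x_n,y_n$ such that $uc^nx_ny_n$ is a loop. Since $b\pm c>2$, the map $\tau_c$ sends $[1,\infty)^2$ into $[b-|c|-1,\infty)^2$, where it is a strict contraction. The endpoint of the path of $uc^n$ therefore converges to the fixed point of $\tau_c$ in this quadrant. Consequently $(x_n,y_n)$ converges to a limit $(x,y)$ that does not depend on $u$.

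Let $n$ tend to infinity along a sequence for which $M(E-c)^n$ tends to the identity. Then
\[
A_E(uc^nx_ny_n)\longrightarrow M(E-y)M(E-x)\,A_E(u).
\]
So the closure of the set of matrices of loops contains a fixed translate of a dense set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:access}]
For $g\in\SL$, put $\Phi(g)=Dg^tDg$. By \eqref{eq:sym}, we have $A_E(w\tilde w)=\Phi(A_E(w))$. Moreover $\Phi(M(t))=M(t)^2=tM(t)-\mathrm{Id}$.

Choose $t$ such that $M(t)$ is elliptic of infinite order, and $t'\notin\{0,t\}$. Then $M(t)^2$ is elliptic of infinite order and does not commute with $M(t')^2$. So the open set of pairs $(g,g')$ with $(\Phi(g),\Phi(g'))\in\Ocal$ is nonempty. By Proposition \ref{prop:loops} and Lemma \ref{lem:mirror}, two neutral words steer $E$. By Lemma \ref{lem:dense}, the matrices of their concatenations are dense.
\end{proof}

\section{One subshift of almost linear complexity serves for all potentials}

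In Lemma \ref{lem:prefix}, the patterns do not depend on $N$. We use this freedom to lower the complexity, and we add the potential to the parameter. For a locally constant $f:X\to\R$, the potential at $x\in X$ is the real word $(f(T^nx))_{n\in\Z}$, where $T$ is the shift.

\begin{thC}
Let $g:\N\to\R$ tend to $+\infty$. There exists a minimal aperiodic subshift $X\subset\{0,1\}^\Z$, with at most $n\,g(n)$ factors of length $n$ for all large $n$, such that the spectrum of every locally constant potential $f:X\to\R$ contains an interval.
\end{thC}

\begin{proof}
Let $F_k$ be the finite-dimensional space of real functions of $x_0,\dots,x_k$, so that $F_k\subset F_{k+1}$. Up to a shift, every locally constant potential is the restriction of an element of some $F_k$.

Start from $S_0=\{0,1\}$. Given $S_k$, let $p_k$ be the concatenation of all its words. We shall set
\[
S_{k+1}=\{p_k\cdot\pi(N_k):\pi\in\Lambda_k\}
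\]
for a finite set $\Lambda_k$ of patterns over $S_k$ and an integer $N_k\ge2$. Each $S_k$ will contain at least two words. All of them begin with $p_{k-1}$, where $p_{-1}$ is the empty word, and $|p_{k-1}|\ge k$ by induction. As in Proposition \ref{prop:word}, the words $p_k$ converge to a uniformly recurrent word $w_\infty$. Let $X$ be its subshift.

For $f\in F_k$ and $w\in S_k^+$, let $f(w)$ be the real word obtained by evaluating $f$ at the first $|w|$ positions of $wp_{k-1}$. Then $f(uv)=f(u)f(v)$, and the definition is consistent as $k$ increases. For $w\in S_k$, the word $wp_{k-1}$ is a factor of $w_\infty$, so $f(w)$ is a factor of the potential. For $\theta=(f,E)$, we put $A_\theta(w)=A_E(f(w))$.

\medskip\noindent\emph{Choice of the patterns.}
Let $G_k$ be the set of $f\in F_k$ satisfying three conditions:
\begin{itemize}
\item $|f|\le k+1$;
\item any two distinct values of $f$ differ by at least $1/(k+1)$;
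\item the words $f(w)$, $w\in S_k$, do not all commute.
\end{itemize}
The first two conditions define a compact set on which the list of equalities between values of $f$ is locally constant. The third depends only on this list. So $G_k$ is compact. Note that $G_0$ contains $f=x_0$.

Let $f\in G_k$, and take $a,a'\in S_k$ such that $f(a)$ and $f(a')$ do not commute. By (B) and (C), there is an energy at which the matrix of $f(a)$ is elliptic of infinite order and does not commute with that of $f(a')$. Hence $S_k$ steers a set $W\times I$, where $W$ is a compact neighborhood of $f$ in $F_k$ and $I$ is a nondegenerate compact interval. Finitely many such $W$ cover $G_k$. Let $P_k$ be the union of the corresponding sets $W\times I$ and of $P_{k-1}$, with $P_{-1}=\emptyset$.

By induction $S_k$ steers $P_{k-1}$, so it steers the nonempty compact set $P_k$. Let $\Lambda_k$ be the set of patterns given by Lemma \ref{lem:prefix} for $P_k$, the prefix $p_k$ and the targets $O_0,\dots,O_{k+1}$. Whatever $N_k$ is, $S_{k+1}$ steers $P_k$, and in particular contains at least two words.

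\medskip\noindent\emph{Spectrum.}
Fix $f$. If the words $f(w)$, $w\in S_k$, all commute for some $k$ with $f\in F_k$, they are powers of a single word. The potential is then periodic, and (B) gives an interval in the spectrum.

Otherwise $f\in G_k$ for $k$ large enough. There is then a nondegenerate interval $I$ with $\{f\}\times I\subset P_j$ for all $j\ge k$. For each $E\in I$, the matrices of the factors of the potential meet every $O_i$. By Proposition \ref{prop:spectrum}, the spectrum contains $I$. For $f=x_0$, which lies in $G_0$, the same density shows that $X$ is aperiodic, as in Corollary \ref{cor:aperiodic}.

\medskip\noindent\emph{Choice of the exponents.}
Put $\ell_0=m_0=C_0=1$ and then replace $m_0$ by $\#S_0=2$. Define $\ell_{k+1}=N_k\ell_k$ and
\[
m_{k+1}=\#\Lambda_k,\qquad C_{k+1}=C_k\max_{(a,a';j_1,\dots,j_t)\in\Lambda_k}\Big(m_k+\sum_{i=1}^t(j_i+2)\Big).
\]
By induction, $S_k$ has at most $m_k$ words, with lengths between $\ell_k$ and $C_k\ell_k$. The numbers $m_{k+1}$ and $C_{k+1}$ do not depend on $N_k$.

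Let $\ell_k\le n\le\ell_{k+1}$. We can write $w_\infty=p_k\,r_1s_1r_2s_2\cdots$, where each $r_i$ is a power of a word of $S_k$ with $|r_i|\ge\ell_{k+1}$, and each $s_i$ belongs to $S_k\cup S_kp_k$. By recurrence, every factor of length $n$ occurs after the initial $p_k$, and thus inside some $r_is_ir_{i+1}$. It is therefore a factor of a bi-infinite word
\[
\cdots aa\,s\,a''a''\cdots,\qquad a,a''\in S_k,\quad s\in S_k\cup S_kp_k.
\]
There are at most $2m_k^3$ such words. The number of factors of length $n$ of each is at most
\[
n+|a|+|s|+|a''|\le n+(m_k+3)C_k\ell_k\le(m_k+4)C_kn.
\]
So $X$ has at most $D_kn$ factors of length $n$, where $D_k=2m_k^3(m_k+4)C_k$.

The number $D_{k+1}$ is known before $N_k$ is chosen. We take $N_k$ so large that $g(n)\ge D_{k+1}$ for all $n\ge\ell_{k+1}$. The required bound then holds for every $n\ge\ell_1$.
\end{proof}

\begin{remark}
These constructions do not control the frequencies of factors. We do not claim that the subshifts are uniquely ergodic, and we leave open whether Theorem 1 holds with this additional requirement.
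\end{remark}

\begin{thebibliography}{99}
\bibitem{And} M. Andrieu. A Rauzy fractal unbounded in all directions of the plane. \emph{C. R. Math. Acad. Sci. Paris} 359, 2021.
\bibitem{ADZ} A. Avila, D. Damanik and Zhenghe Zhang. Singular density of states measure for subshift and quasi-periodic Schrödinger operators. \emph{Comm. Math. Phys.} 330, 2014.
\bibitem{BLS} J. Baker, M. Loss and G. Stolz. Minimizing the ground state energy of an electron in a randomly deformed lattice. \emph{Comm. Math. Phys.} 283, 2008.
\bibitem{BIST} J. Bellissard, B. Iochum, E. Scoppola and D. Testard. Spectral properties of one dimensional quasi-crystals. \emph{Comm. Math. Phys.} 125, 1989.
\bibitem{BBD} J. Bochi, C. Bonatti and L. J. Díaz. Robust vanishing of all Lyapunov exponents for iterated function systems. \emph{Math. Z.} 276, 2014.
\bibitem{DFLY} D. Damanik, J. Fillman, M. Lukic and W. Yessen. Characterizations of uniform hyperbolicity and spectra of CMV matrices. \emph{Discrete Contin. Dyn. Syst. Ser. S} 9, 2016.
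\bibitem{DHKS} D. Damanik, D. Hundertmark, R. Killip and B. Simon. Variational estimates for discrete Schrödinger operators with potentials of indefinite sign. \emph{Comm. Math. Phys.} 238, 2003.
\bibitem{DLa} D. Damanik and D. Lenz. A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem. \emph{Duke Math. J.} 133, 2006.
\bibitem{DLb} D. Damanik and D. Lenz. Zero-measure Cantor spectrum for Schrödinger operators with low-complexity potentials. \emph{J. Math. Pures Appl.} 85, 2006.
\bibitem{Joh} R. Johnson. Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients. \emph{J. Differential Equations} 61, 1986.
\bibitem{Jor} T. Jørgensen. On discrete groups of Möbius transformations. \emph{Amer. J. Math.} 98, 1976.
\bibitem{KS} R. Killip and B. Simon. Sum rules for Jacobi matrices and their applications to spectral theory. \emph{Ann. of Math.} 158, 2003.
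\bibitem{Sim} B. Simon. \emph{Orthogonal Polynomials on the Unit Circle. Part 2: Spectral Theory}. American Mathematical Society, 2005.
\bibitem{Zha} Zhiyuan Zhang. On the spectrums of ergodic Schrödinger operators with finitely valued potentials. arXiv:1502.02317, 2015.
\end{thebibliography}

\end{document}
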